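\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\G{\Gamma}
\newcommand\Ra{\mathbb R}
\newcommand\Za{\mathbb Z}
\newcommand\Ea{\mathbb E}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\asdim}{asdim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{step}{Step}

\begin{document}

\title[Embeddings in solvable groups]{Quasi-isometric embeddings and
rigidity of solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated amenable group is elementary
amenable if it embeds quasi-isometrically in $\Sol$, in a group
$\Ra\ltimes\Ra^n$ defined by a matrix with no eigenvalue of modulus
one, or in a Diestel--Leader graph. If the group is infinite, a
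subgroup of index at most two is an extension of $\Za$ by a locally
virtually nilpotent normal subgroup. For the Lie groups, the Hirsch
length is maximal exactly when the embedding is a quasi-isometry, and
the group is then virtually polycyclic. This extends the rigidity
theorem of Eskin, Fisher and Whyte for $\Sol$ from quasi-isometries to
embeddings, with no assumption on the size of the image.
\end{abstract}

\maketitle

\section{Introduction and statements of rigidity results}
\label{section:rigidity}

A finite generating set of a group $\G$ determines a word length
$|\cdot|$ and a metric $d(g,g')=|g^{-1}g'|$. Whether $\G$ admits a
map of the following kind to a given space does not depend on the
generating set.

\begin{defn}
A map $f:X\to Y$ of metric spaces is a {\em quasi-isometric embedding}
if, for some $C\ge1$ and all $x,x'\in X$,
$$C^{-1}d(x,x')-C\le d(f(x),f(x'))\le C\,d(x,x')+C.$$
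It is a {\em quasi-isometry} if, in addition, $Y$ lies in a bounded
neighborhood of $f(X)$.
\end{defn}

Eskin, Fisher and Whyte showed that a group quasi-isometric to $\Sol$
is virtually a lattice in $\Sol$, and obtained related results for
$\Ra\ltimes\Ra^n$ and for the Diestel--Leader graphs $DL(p,q)$
\cite{EFW1,EFW2}; see also \cite{Dy,Pe}. Their conjecture that a group
quasi-isometric to a polycyclic group is virtually polycyclic is
proved in the recent preprint \cite{OAI}.

Quasi-isometries are the geometric counterpart of inclusions of
cocompact lattices, and quasi-isometric embeddings are the counterpart
of undistorted subgroups. Since subgroups of solvable groups are
solvable, one is led to ask:

\begin{question}\label{question}
Suppose a finitely generated amenable group $\G$ embeds
quasi-isometrically in a connected solvable Lie group. Is $\G$
elementary amenable?
\end{question}

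\noindent{\bf Remarks:}
\begin{enumerate}
\item Amenability is automatic for a group quasi-isometric to a
polycyclic group. Here it must be assumed, since free groups and
surface groups embed in the hyperbolic planes of $\Sol$.

\item One cannot ask that $\G$ be virtually solvable. The group
$(\Za/2)\wr\Za$ embeds quasi-isometrically in $\Sol$ \cite{HMT}. Hence
so does its finite index subgroup $(\Za/2)^k\wr\Za$, and so does
$F\wr\Za$ for every finite group $F$.

\item The closest earlier results give one homomorphism to $\Za$.
Following work of Shalom \cite{Sh} and Erschler--Ozawa \cite{EO},
Erschler and Mitrofanov showed that an infinite finitely generated
amenable group of finite Assouad--Nagata dimension virtually maps onto
$\Za$ \cite{EM}. This covers the groups in Question~\ref{question},
but does not describe the kernel. Other obstructions to embeddings in
Lie groups are found in \cite{HMT}.

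\item The proofs in \cite{EFW2,Pe,OAI} show that a quasi-isometry
respects height up to bounded error, and they use its inverse. An
embedding need not respect height, as a non-vertical geodesic in a
hyperbolic plane of $\Sol$ already shows.
\end{enumerate}

We answer Question~\ref{question} for a class of spaces which includes
all the model spaces of \cite{EFW1}. For $\Sol$ the result is as
follows.

\begin{theorem}\label{theorem:sol}
Let $\G$ be a finitely generated amenable group that embeds
quasi-isometrically in $\Sol$. Then one of the following holds.
\begin{itemize}
\item[(a)] The embedding is a quasi-isometry, and $\G$ is virtually a
lattice in $\Sol$.
\item[(b)] The embedding is not a quasi-isometry, and $\G$ is (locally
finite)-by-(virtually solvable) of Hirsch length at most two.
\end{itemize}
If $\G$ is finitely presented and {\rm(b)} holds, then, up to finite
index and finite kernel, $\G$ is trivial, $\Za$, or a
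Baumslag--Solitar group $BS(1,q)$ with $q\ge2$.
\end{theorem}

The general theorem uses only one property of the target. We write
$\osc_\gamma h$ for the difference between the maximum and the minimum
of a function $h$ on a path $\gamma$.

\begin{defn}\label{defn:height}
A {\em logarithmic height function} on a geodesic space $X$ is a
Lipschitz map $h:X\to\Ra$ such that, for some $C$, the endpoints of
every path $\gamma$ of length $L$ are at distance at most
$$C\bigl(1+\osc_\gamma h+\log(1+L)\bigr).$$
\end{defn}

\begin{theorem}\label{theorem:main}
Let $X$ be a geodesic space with a logarithmic height function, and
let $\G$ be an infinite finitely generated amenable group that embeds
quasi-isometrically in $X$. Then $\G$ has a subgroup
$\G_0=N\rtimes\Za$ of index at most two such that every finitely
generated subgroup of $N$ is virtually nilpotent. In particular $\G$
is elementary amenable. Moreover:
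\begin{itemize}
\item[(a)] If $X$ has finite asymptotic dimension, then $\G$ is
(locally finite)-by-(virtually solvable) of finite Hirsch length.
\item[(b)] If $\G$ is finitely presented, then $\G_0$ is an ascending
HNN extension of a finitely generated virtually nilpotent group.
\end{itemize}
\end{theorem}

Here the Hirsch length of $\G$ is $m+1$, where $m$ is the supremum of
the Hirsch lengths of the finitely generated subgroups of $N$. The
next two theorems give the main examples.

\begin{theorem}\label{theorem:lie}
Let $G=U\rtimes\Ra$, where $U$ is a simply connected nilpotent Lie
group and $1\in\Ra$ acts on $U/[U,U]$ with no eigenvalue of modulus
one. Let $f:\G\to G$ be a quasi-isometric embedding of an infinite
finitely generated amenable group. Then Theorem~\ref{theorem:main}
applies, and $\G$ has Hirsch length at most $\dim G$. Equality holds
if and only if $f$ is a quasi-isometry, and in that case $\G$ is
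virtually polycyclic.
\end{theorem}

\begin{theorem}\label{theorem:dl}
A finitely generated amenable group that embeds quasi-isometrically in
$DL(p,q)$ is virtually (locally finite)-by-cyclic.
\end{theorem}

\noindent{\bf Remarks:}
\begin{enumerate}
\item In Theorem~\ref{theorem:lie}, $U$ need not be abelian, the
action need not be diagonalizable, and $G$ need not be unimodular.

\item We use none of the rigidity theorems quoted above. So we obtain
new proofs of \cite[Theorem~1.3]{EFW1} on $\Sol$, and of the virtual
polycyclicity of groups quasi-isometric to the unimodular groups
$\Ra\ltimes\Ra^n$ considered there. We do not recover the
identification of the ambient Lie group in \cite{Dy}.

\item Question~\ref{question} remains open for general solvable Lie
groups; see \S\ref{subsection:higher}. In particular our results do
not contain the higher rank cases of \cite{Pe,OAI}.

\item Besides classical results, the proof uses one recent theorem of
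Eberhard, Maini, Sabatini and Tracey. It is stated below as
Theorem~\ref{theorem:emst}.
\end{enumerate}

\section{Embeddings respect height on average}
\label{section:height}

Let $f:\G\to X$ be as in Theorem~\ref{theorem:main}. Fix a finite
symmetric generating set $S$ containing $1$, so that the ball $B(r)$
has at most $|S|^r$ elements. An edge path in $\G$ gives a path in $X$
by joining the images of consecutive vertices with geodesics. Hence
there is $C\ge1$ such that the function $u=h\circ f-h(f(1))$ satisfies
\begin{equation}\label{eq:height}
\begin{aligned}
|u(gs)-u(g)|&\le C,\\
d(\gamma_0,\gamma_L)&\le C\bigl(1+\osc_\gamma u+\log(1+L)\bigr)
\end{aligned}
\end{equation}
for all $g\in\G$, all $s\in S$ and all edge paths
$\gamma=(\gamma_0,\dots,\gamma_L)$.

Let $\Omega$ be the set of all $u:\G\to\Ra$ which vanish at $1$ and
satisfy \eqref{eq:height}. It is nonempty and compact under pointwise
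convergence. The group acts on it on the right by
$$(u\cdot g)(x)=u(gx)-u(g).$$
By amenability there is an ergodic invariant probability measure $P$
on $\Omega$. We write $\Ea$ for expectation. This use of a compact
space of maps, and of the cohomology of the resulting unitary
representation, comes from Shalom \cite{Sh}.

\begin{theorem}\label{theorem:average}
A subgroup of index at most two in $\G$ maps onto $\Za$. If
$\varphi:\G\to\Za$ is a surjective homomorphism, then there is
$\kappa\ne0$ such that
$$\Ea\,|u(g)-\kappa\varphi(g)|=o(|g|).$$
\end{theorem}

For the next two statements, replace $\G$ by a subgroup of index at
most two with a surjection $\varphi:\G\to\Za$. Put $N=\ker\varphi$,
choose $t$ with $\varphi(t)=1$, and choose $S$ to contain $t$. Define
$C$, $\Omega$ and $P$ for this group. Recall that a subgroup $H$ is
{\em commensurated} if $H\cap gHg^{-1}$ has finite index in $H$ for
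every $g\in\G$.

\begin{theorem}\label{theorem:kernel}
The group $N$ is an increasing union of finitely generated subgroups
that are commensurated in $\G$. For every $\beta>0$, the ball of
radius $n$ in any finitely generated subgroup of $N$, with its own
word metric, has at most $\exp(n^\beta)$ elements for all large $n$.
\end{theorem}

\begin{theorem}\label{theorem:normal}
A finitely generated subgroup of $N$ that is normalized by $t$ is
virtually nilpotent.
\end{theorem}

\noindent{\bf Remark:} For quasi-isometries the height error is
bounded, and polynomial growth in the kernel follows at once. This is
how \cite{OAI} concludes. An estimate in mean says nothing about the
rare places where a long path in $N$ has large height.
Theorems~\ref{theorem:kernel} and~\ref{theorem:normal} take the place
of the bounded error.

\section{Geometry of the model spaces}
\label{section:geometry}

\begin{lemma}\label{lemma:models}
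The groups $G$ of Theorem~\ref{theorem:lie} and the graphs $DL(p,q)$
have logarithmic height functions and finite asymptotic dimension. For
$DL(p,q)$ the term $\log(1+L)$ can be omitted.
\end{lemma}

\begin{proof}
Give $G$ a left invariant Riemannian metric, and let $h$ be the
projection to $\Ra$. Write a path starting at the identity as
$x(s)z(s)$, with $x(s)\in U$ and $z(s)\in\Ra$. If its length is $L$
and $|z(s)|\le r$, then $x(s)$ has length at most $Ce^{Cr}L$ in the
intrinsic metric of $U$. By the hypothesis on eigenvalues, $U$ is the
exponential radical of $G$, so
$d_G(1,x)\le C\log(2+d_U(1,x))$ for $x\in U$ \cite{Os}. This gives the
required bound. Also $\asdim G=\dim G$ by \cite{CG}.

The graph $DL(p,q)$ is undistorted in a product of two trees, so its
asymptotic dimension is finite. Suppose a path has heights in an
interval $[a,b]$ with integer ends. Then its endpoints have a common
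ancestor at height $b$ in one tree, and at height $a$ in the other. We
can therefore join them by rising to height $b$, descending to height
$a$ and rising again. This takes at most $3(b-a)$ steps.
\end{proof}

The next lemma, together with \eqref{eq:height}, says that a rectangle
in $\G$ whose opposite sides are far apart has exponentially large
area. The idea is related to the subexponential corank of Buyalo and
Schroeder \cite{BuS}. Two points of $\Za^2$ are called adjacent if
their $\ell^\infty$ distance is $1$.

\begin{lemma}[Rectangles]\label{lemma:hex}
Let $u\in\Omega$ and $D\ge1$. Suppose that
$\Psi:\{0,\dots,a\}\times\{0,\dots,b\}\to\G$ sends adjacent points to
points at distance at most $D$. Then the images of some two opposite
sides are joined by an edge path $\gamma$ of length at most
$D(a+1)(b+1)$ with $\osc_\gamma u\le4CD$.
\end{lemma}

\begin{proof}
Color a point $p$ by the parity of the integer
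$\lfloor u(\Psi(p))/2CD\rfloor$. At adjacent points this integer
changes by at most one, so it is constant along a monochromatic path.
By the Hex theorem \cite{Ga}, a simple monochromatic path joins two
opposite sides. Join the images of its consecutive points by
geodesics.
\end{proof}

\section{Proofs}
\label{section:proofs}

We prove Theorem~\ref{theorem:average} in \S\ref{subsection:paths},
Theorem~\ref{theorem:kernel} in \S\ref{subsection:averaging}, and
Theorem~\ref{theorem:normal} in \S\ref{subsection:normal}. The results
of \S\ref{section:rigidity} are deduced in
\S\ref{subsection:deduction}.

\subsection{Behavior of random paths}\label{subsection:paths}

For a subgroup $N$ and an integer $r\ge1$, put
$$N_r=N\cap B(r),\qquad
\epsilon(r)=\frac1r\max_{g\in N_r}\Ea|u(g)|.$$
Fix an integer $C_1\ge C(2C+3)$. It is essential in what follows that
$C_1$ does not depend on the number of factors in the next lemma.

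\begin{lemma}[Products]\label{lemma:products}
Suppose $\epsilon(r)\to0$. For every $A$ and all sufficiently large
$r$, any product of $A$ elements of $N_r$ lies in $N_{C_1r}$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_A\in N_r$. For large $r$,
$$\sum_{j=1}^A\Ea|u(g_1\cdots g_j)|\le A^2r\,\epsilon(Ar)\le r.$$
So some $u\in\Omega$ satisfies $|u|\le r$ at all the partial products.
Joining these by geodesics gives a path of length at most $Ar$ on
which $u$ oscillates by at most $(2+2C)r$. Now apply
\eqref{eq:height}.
\end{proof}

Let $\G$ act on the right on a standard probability space $\Xi$,
preserving the measure. A {\em form} is a family $J=(J_s)_{s\in S}$ of
real functions in $L^2(\Xi)$ with $J_{s^{-1}}(\xi s)=-J_s(\xi)$. We
use the inner product $\langle J,J'\rangle=\sum_s\Ea(J_sJ'_s)$. For
$F\in L^2(\Xi)$, set $(dF)_s(\xi)=F(\xi s)-F(\xi)$. Then
$$\langle J,dF\rangle=-2\,\Ea\Bigl(F\sum_sJ_s\Bigr).$$
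So the orthogonal complement of the forms $dF$ consists of the
{\em divergence free} forms, those with $\sum_sJ_s=0$.

A {\em random Lipschitz function} is a measurable family of uniformly
Lipschitz functions $u_\xi:\G\to\Ra$ with $u_\xi(1)=0$ and
$u_{\xi g}=u_\xi\cdot g$. It defines the form $b_s(\xi)=u_\xi(s)$. Its
{\em harmonic part} is the orthogonal projection of $b$ to the
divergence free forms.

\begin{lemma}\label{lemma:flow}
Suppose $\Xi$ is ergodic. Let $u,u'$ be random Lipschitz functions
with harmonic parts $v,v'$, and suppose $u_\xi\in\Omega$ almost
surely. Then $v'\in\Ra v$.
\end{lemma}

\begin{proof}
Let $b,b'$ be the forms of $u,u'$. It suffices to show that a
divergence free $J$ orthogonal to $b$ is also orthogonal to $b'$.

Write $J_s=J_s^+-J_s^-$ for the positive and negative parts, and put
$w=\sum_s(1+J_s^+)$. Consider the Markov chain which, at $\xi$,
chooses $s$ with probability $(1+J_s^+(\xi))/w(\xi)$ and moves to
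$\xi s$. Since $J$ is divergence free,
$$\sum_s\bigl(1+J^+_{s^{-1}}(\xi s)\bigr)
=\sum_s\bigl(1+J_s^-(\xi)\bigr)=w(\xi).$$
Thus the measure with density $w/\Ea w$ is stationary. Every generator
has positive probability, so an invariant set for the chain is
$\G$-invariant. The stationary process of states and steps is
therefore ergodic.

Let $\xi$ be the initial state and $\gamma_n$ the product of the first
$n$ steps. By the ergodic theorem and the antisymmetry of forms,
almost surely
$$\frac{u_\xi(\gamma_n)}n\longrightarrow
\frac{\sum_s\Ea\bigl((1+J_s^+)b_s\bigr)}{\Ea w}
=\frac{\langle J,b\rangle}{2\,\Ea w}=0.$$
So $u_\xi$ oscillates by $o(n)$ during the first $n$ steps. By
\eqref{eq:height}, $|\gamma_n|=o(n)$, and hence
$u'_\xi(\gamma_n)=o(n)$. The same limit formula for $u'$ now gives
$\langle J,b'\rangle=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:average}]
Take $\Xi=(\Omega,P)$ and $b_s(u)=u(s)$, with harmonic part $v$. The
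form $v$ is a limit of forms $b-dF_n$, so its sum around every loop
vanishes almost surely. It thus integrates to functions
$v_u:\G\to\Ra$ with $v_u(1)=0$ and $v_{u\cdot g}=v_u\cdot g$. These
are harmonic because $v$ is divergence free. Summing $b-dF_n-v$ along
a geodesic gives
$$\Ea|u(g)-v_u(g)|\le\|b-dF_n-v\|\,|g|+2\|F_n\|,$$
and therefore
\begin{equation}\label{eq:sublinear}
\Ea|u(g)-v_u(g)|=o(|g|).
\end{equation}

If $v=0$, Lemma~\ref{lemma:products} applies with $N=\G$ and gives
$B((C_1+1)r)=B(C_1r)$ for large $r$. This is impossible since $\G$ is
infinite. By ergodicity, $v_u\ne0$ almost surely.

Apply Lemma~\ref{lemma:flow} to the two coordinates on the ergodic
components of $(\Omega\times\Omega,P\times P)$. On almost every
component the harmonic parts are still given by $v$: we may assume
$\sum_n\|b-dF_n-v\|^2<\infty$, and then the convergence holds on
almost every component. Thus $v_{u'}\in\Ra v_u$ for almost every pair
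$(u,u')$. By Fubini's theorem, $v_u=c(u)v_0$ for a fixed nonzero
harmonic function $v_0$.

It follows that $v_0\cdot g=\chi(g)v_0$ for a homomorphism
$\chi:\G\to\Ra^\times$. Since $c(u\cdot g)=\chi(g)c(u)$ and $P$ is
invariant, $\chi$ takes values in $\{\pm1\}$. For $g\in\ker\chi$ and
$x\in\G$ we have $v_0(gx)=v_0(g)+v_0(x)$. If $v_0$ vanished on
$\ker\chi$, it would take finitely many values, and so would vanish by
the maximum principle. Thus $\ker\chi$ has a nonzero homomorphism to
$\Ra$. Being finitely generated, it maps onto $\Za$.

Finally let $\varphi:\G\to\Za$ be onto. Its form is nonzero and
divergence free. Lemma~\ref{lemma:flow}, with $\Xi=\Omega$ and
$u'=\varphi$, gives $v_u=\kappa\varphi$ with $\kappa\ne0$. Now use
\eqref{eq:sublinear}.
\end{proof}

\subsection{Averaging}\label{subsection:averaging}

From now on $\varphi$, $t$ and $N=\ker\varphi$ are as in
\S\ref{section:height}. By Theorem~\ref{theorem:average},
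$\epsilon(r)\to0$. For a probability measure $\nu$ on $N$, put
$$\delta_\nu(g)=\sum_{x\in N}|\nu(xg)-\nu(x)|=\delta_\nu(g^{-1}).$$

\begin{lemma}\label{lemma:folner}
There is a function $\eta(r)\to0$ with the following property. For all
large $r$ and every symmetric probability measure $\mu$ on $N_r$,
there is a probability measure $\nu$ on $N_{C_1r}$ with
$\sum_g\mu(g)\delta_\nu(g)\le\eta(r)$.
\end{lemma}

\begin{proof}
The formula $(u,z)\cdot g=(u\cdot g,z+u(g))$ defines a measure
preserving action on $\Omega\times\Ra$. Average this action with
respect to $\mu$, and let $T$ be the compression of the resulting
operator to $L^2(\Omega\times[0,r))$. We normalize the measure on
$\Omega\times[0,r)$ to have mass one. Then $T$ is self-adjoint and
$\langle T1,1\rangle\ge1-\epsilon(r)$. Put $L=2r^2$. Since $L$ is
even, the spectral theorem and Jensen's inequality give
$$\langle T^L1,1\rangle\ge(1-\epsilon(r))^L.$$

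Let $X_j$ be the $\mu$-random walk on $N$ starting at $1$, chosen
independently of $(u,z)$. The left side is the probability that
$z+u(X_j)\in[0,r)$ for all $j\le L$. On this event, join consecutive
$X_j$ by geodesics. We get a path of length at most $Lr$ on which $u$
oscillates by at most $(1+2C)r$. For large $r$, \eqref{eq:height}
shows that $X_0,\dots,X_L$ all lie in $B=N_{C_1r}$.

Let $Q$ be the symmetric matrix $(\mu(x^{-1}y))_{x,y\in B}$. We have
shown that $(Q^L1_B)(1)\ge(1-\epsilon(r))^L$. Hence
$$\|Q\|\ge(1-\epsilon(r))\,|B|^{-1/2L}
\ge(1-\epsilon(r))\,|S|^{-C_1/4r},$$
and the right side tends to $1$. Take a nonnegative unit eigenvector
$\xi$ of $Q$ with eigenvalue $\|Q\|$, and extend it by zero to $N$.
Then
$$\sum_g\mu(g)\|\xi(\cdot\,g)-\xi\|_2^2=2(1-\|Q\|).$$
The measure $\nu=\xi^2$ satisfies
$\delta_\nu(g)\le2\|\xi(\cdot\,g)-\xi\|_2$, and the lemma follows.
\end{proof}

The measure $\nu$ has entropy $O(r)$. We will see that a long chain of
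subgroups, each of infinite index in the next, would force more
entropy than this.

\begin{proof}[Proof of Theorem~\ref{theorem:kernel}]
We begin with growth. Fix $A\ge2$, and take $r$ so large that $N_r$
contains the given generators and Lemma~\ref{lemma:products} holds
from $r$ on. By induction, words of length $A^j$ lie in $N_{C_1^jr}$.
So the logarithm of the growth function is
$O(n^{\log C_1/\log A})$. As $A$ is arbitrary, the bound follows.

Let $H_j$ be the subgroup generated by $N_{2j}$. Then
$sH_{j-1}s^{-1}\subset H_j$ for all $s\in S$. If $[H_j:H_{j-1}]$ is
finite, it follows that $H_{j-1}\cap sH_{j-1}s^{-1}$ has finite index
in $sH_{j-1}s^{-1}$. Since $S$ is symmetric, $H_{j-1}$ is then
commensurated. So it suffices to show that $[H_j:H_{j-1}]$ is finite
for infinitely many $j$.

Suppose not. Fix $M\ge16$, put $\theta=M^{-1/2}$, and let $n$ be
large. For $n<j\le2n$ the Schreier graph of $H_{j-1}\backslash H_j$ is
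connected and infinite. So there are elements
$g_{j,1},\dots,g_{j,M}\in H_j$ in distinct right cosets of $H_{j-1}$,
each a product of at most $M$ elements of $N_{2j}$. By
Lemma~\ref{lemma:products} they lie in $N_r$, where $r=4C_1n$. Apply
Lemma~\ref{lemma:folner} to the uniform measure on the list of all
$g_{j,i}^{\pm1}$. This gives a probability measure $\nu$ on
$N_{C_1r}$ with
$$\frac1{nM}\sum_{j,i}\delta_\nu(g_{j,i})\le\eta(r).$$

Put
$$E_j=\{x\in N:\nu(xH_{j-1})>\theta\,\nu(xH_j)\}.$$
In each left coset of $H_j$ that meets $E_j$, choose one left coset of
$H_{j-1}$ contained in $E_j$. The union $E_j'$ of the chosen cosets
satisfies $\nu(E_j')\ge\theta\nu(E_j)$. The $M$ sets $E'_jg_{j,i}$ are
pairwise disjoint, so
$$1\ge\sum_i\nu(E'_jg_{j,i})
\ge M\theta\,\nu(E_j)-\sum_i\delta_\nu(g_{j,i}).$$
Averaging over $j$, we get, for large $n$,
$$\frac1n\sum_j\nu(E_j)\le\frac{M^{-1}+\eta(r)}\theta\le\frac12.$$

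For $x$ in the support of $\nu$,
$$\nu(x)\le\frac{\nu(xH_n)}{\nu(xH_{2n})}
=\prod_{j=n+1}^{2n}\frac{\nu(xH_{j-1})}{\nu(xH_j)}
\le\theta^{\#\{j\,:\,x\notin E_j\}}.$$
Taking logarithms and integrating against $\nu$ gives
$$\frac n4\log M\le-\sum_x\nu(x)\log\nu(x)
\le\log|N_{C_1r}|\le4C_1^2n\log|S|.$$
This is false if $M$ was chosen large enough.
\end{proof}

\subsection{The proof of Theorem~\ref{theorem:normal}}
\label{subsection:normal}

The outline is that of Gromov's polynomial growth theorem \cite{Gr}.
We make the group act on a proper limit space, apply the solution of
Hilbert's fifth problem, and pass to the kernel. Here the limit space
is built from the automorphism $\alpha(g)=t^{-1}gt$ of $N$. We need
two preliminary lemmas.

\begin{lemma}\label{lemma:rosset}
Let $K$ be a finitely generated group of subexponential growth, and
let $K'$ be a normal subgroup with $K/K'$ virtually nilpotent. Then
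$K'$ is finitely generated. If $K'$ is virtually nilpotent, so is $K$.
\end{lemma}

\begin{proof}
In a finitely generated group of subexponential growth, a normal
subgroup with solvable quotient is finitely generated \cite{Ro}. Apply
this to a finite index subgroup of $K$ containing $K'$. If $K'$ is
virtually nilpotent, then $K$ is virtually polycyclic, and the
Milnor--Wolf theorem applies.
\end{proof}

For a finite set $F\subset N$, let $W(F,k,n)$ be the set of products
\begin{equation}\label{eq:digits}
f_0\,\alpha^{-k}(f_1)\,\alpha^{-2k}(f_2)\cdots
\alpha^{-(n-1)k}(f_{n-1}),\qquad f_i\in F.
\end{equation}

\begin{lemma}\label{lemma:digits}
For fixed $F$ and $k\ge1$, we have $W(F,k,n)\subset N_{4C_1kn}$ for
all large $n$.
\end{lemma}

\begin{proof}
Suppose $F\subset B(\ell)$ and $n\ge\ell\ge1$. Cut \eqref{eq:digits}
into at most $\ell$ blocks, each with at most $\lceil n/\ell\rceil$
factors. A block has the form
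$t^{ka}f_at^kf_{a+1}\cdots t^kf_bt^{-kb}$, so it lies in $N_{4kn}$.
Apply Lemma~\ref{lemma:products} with $A=\ell$.
\end{proof}

Suppose now that $K\le N$ is finitely generated, that $\alpha(K)=K$,
and that $K$ is not virtually nilpotent. Let $Y$ be a finite symmetric
generating set of $K$ containing $1$, with word length $|\cdot|_Y$.
The numbers $c_n=\max_{y\in Y}|\alpha^n(y)|_Y$ are submultiplicative,
so
$$\lambda=\lim_nc_n^{1/n}=\inf_nc_n^{1/n}$$
exists. Put $\sigma=\max_{s\in S}|\varphi(s)|$ and
$\lambda_0=\exp(1/C\sigma)$. Note that $\lambda_0>1$ does not depend
on $K$.

\begin{step}\label{step:growth}
We have $\lambda\ge\lambda_0$.
\end{step}

If $|g|=O(\log(2+|g|_Y))$ on $K$, then $K$ has polynomial growth,
contrary to Gromov's theorem. So there is a sequence of elements
$g\in K$ for which $r=|g|\to\infty$ and $L=|g|_Y$ satisfies
$\log L=o(r)$.

Fix $k$ and put $c=c_k$. For each $y\in Y$, choose a word of length
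exactly $c$ in $Y$ representing $\alpha^k(y)$. Start from a word of
length $L$ for $g$ and make these substitutions $i$ times. The result
is a word of length $Lc^i$ for $\alpha^{ik}(g)$. Let $p_i(a)\in K$ be
its prefix of length $a$. Then $p_{i+1}(ca)=t^{-k}p_i(a)t^k$. With
$n=\lfloor r/4k\rfloor$, define
$$\Psi(a,i)=t^{ik}\,p_i\bigl(\lfloor ac^{i-n}\rfloor\bigr),
\qquad0\le a\le Lc^n,\quad0\le i\le n.$$
Adjacent points have images at distance at most a constant $D$, which
depends on $Y$ and $k$ but not on $g$.

The function $\varphi\circ\Psi$ equals $0$ on the bottom side and $nk$
on the top side. The images of these sides are therefore a distance at
least $nk/\sigma$ apart. The left and right sides map to the points
$t^{ik}$ and $gt^{ik}$, so their images are at least $r-2nk\ge r/2$
apart. By Lemma~\ref{lemma:hex} and \eqref{eq:height},
$$\frac{nk}\sigma
\le C\Bigl(1+4CD+\log\bigl(1+D(Lc^n+1)(n+1)\bigr)\Bigr)
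\le Cn\log c+o(r).$$
Letting $r\to\infty$ gives $\log c_k\ge k/C\sigma$. This holds for
every $k$, which proves Step~\ref{step:growth}.

\begin{step}\label{step:norm}
There is a symmetric subadditive function $\|\cdot\|:K\to[0,\infty)$,
vanishing at $1$ but not identically zero, with
$\|\alpha(g)\|=\lambda\|g\|$. The metric space it defines has proper
completion.
\end{step}

We average as in Patterson's construction. For $z>\lambda$ put
$$\Sigma(z)=\sum_{n\ge0}z^{-n}c_n,\qquad
\|g\|_z=\frac1{\Sigma(z)}\sum_{n\ge0}z^{-n}|\alpha^n(g)|_Y.$$
Then
$$\|g\|_z\le|g|_Y,\qquad\sum_{y\in Y}\|y\|_z\ge1,\qquad
\|\alpha(g)\|_z=z\|g\|_z-\frac{z|g|_Y}{\Sigma(z)}.$$
Since $c_n\ge\lambda^n$, we have $\Sigma(z)\to\infty$ as
$z\downarrow\lambda$. A pointwise subsequential limit is the required
function.

Let $Z$ be the completion of the metric space associated with the
pseudometric $\|g^{-1}g'\|$, and let $o\in Z$ be the image of $1$. The
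group $K$ acts isometrically on $Z$. The automorphism $\alpha$ induces
a similarity $\hat\alpha$ of $Z$ with ratio $\lambda$, which fixes $o$
and conjugates $g$ to $\alpha(g)$. Let $K'$ be the kernel of the
action. Then $\alpha(K')=K'$, and $\|\cdot\|$ descends to $K/K'$. We
claim:

\begin{itemize}
\item[$(*)$] Let $F\subset K$ be a finite set of elements of norm at
most $R$, at mutual distance at least $\rho>0$. If
$\lambda^k>1+2R/\rho$, then the $|F|^n$ products \eqref{eq:digits} are
distinct in $K/K'$.
\end{itemize}

Suppose two of the products agree in $K/K'$, and let $i$ be the first
index with $f_i\ne f'_i$. Cancel the earlier factors and apply
$\alpha^{ik}$. This gives
$$\rho\le\|f_i^{-1}f_i'\|\le2R\sum_{j\ge1}\lambda^{-jk}<\rho,$$
a contradiction. So $(*)$ holds.

By $(*)$ and Lemma~\ref{lemma:digits}, every such $F$ has at most
$|S|^{4C_1k}$ elements. Thus balls in $Z$ are totally bounded, and $Z$
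is proper.

\begin{step}\label{step:lie}
The group $K/K'$ is virtually nilpotent.
\end{step}

Let $I$ be the closure of $K/K'$ in $\Isom(Z)$. It is locally compact
and acts properly and transitively on $Z$. Let $I^\circ$ be its
identity component and $I_o$ the compact stabilizer of $o$. In the
totally disconnected group $I/I^\circ$, the image of $I_o$ lies in a
compact open subgroup. Let $I_1\le I$ be the preimage of this
subgroup.

As $\rho\to0$, the compact sets $\{g\in I:d(go,o)\le\rho\}$ decrease
to $I_o$, so one of them lies in $I_1$. Hence $I_1$ contains the image
of $\alpha^{-n}(Y)$ for large $n$. This set generates $K$, and $I_1$
is closed, so $I_1=I$. Thus $I/I^\circ$ is compact.

By the Gleason--Yamabe theory \cite{MZ}, $I$ has a largest compact
normal subgroup $V$, and $I/V$ is a Lie group with finitely many
components. The similarity $\hat\alpha$ normalizes $I$, and hence $V$.
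So the bounded set $Vo$ is $\hat\alpha$-invariant, and must equal
$\{o\}$. Since $V$ is normal and $I$ is transitive, $V$ is trivial.

A finite index subgroup of $K/K'$ therefore lies in a connected Lie
group. It has subexponential growth by Theorem~\ref{theorem:kernel}.
By the Tits alternative, its image under the adjoint representation is
virtually solvable, and the kernel of that representation is central.
So $K/K'$ is virtually solvable. By the Milnor--Wolf theorem it is
virtually nilpotent.

\begin{step}
Iterating Steps~\ref{step:growth}--\ref{step:lie} gives a
contradiction.
\end{step}

By Lemma~\ref{lemma:rosset}, $K'$ is finitely generated and not
virtually nilpotent. It is also $\alpha$-invariant. So we obtain an
infinite chain
$$K=K_0\ge K_1\ge K_2\ge\cdots,\qquad K_{i+1}=K_i'.$$
Choose $f_i\in K_i$ of nonzero norm, for the norm attached to $K_i$.
Fix $k$ with $\lambda_0^k>3$. By Step~\ref{step:growth} and $(*)$, the
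set $W_i=W(\{1,f_i\},k,n)\subset K_i$ consists of $2^n$ elements that
are distinct modulo $K_{i+1}$.

Reducing successively modulo $K_1,K_2,\dots$, we see that the product
set $W_0W_1\cdots W_{m-1}$ has $2^{mn}$ elements. For fixed $m$ and
large $n$, Lemmas~\ref{lemma:digits} and~\ref{lemma:products} place
this set in $B(4C_1^2kn)$. Hence $2^m\le|S|^{4C_1^2k}$ for every $m$,
which is absurd. This proves Theorem~\ref{theorem:normal}. \qed

\subsection{Deduction of the rigidity results}
\label{subsection:deduction}

To pass from normal to commensurated subgroups, we use the gap theorem
for groups acting on rooted trees of bounded degree. The following
weak form is enough.

\begin{theorem}[Eberhard--Maini--Sabatini--Tracey \cite{EMST}]
\label{theorem:emst}
Let $H$ be a finitely generated group acting faithfully on a rooted
tree of bounded degree. Suppose that, for every $\beta>0$, the growth
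function of $H$ is at most $\exp(n^\beta)$ for all large $n$. Then $H$
is virtually nilpotent.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
As before, we replace $\G$ by the subgroup $\G_0=N\rtimes\Za$. Let
$H\le N$ be finitely generated and commensurated. By
Theorem~\ref{theorem:kernel}, it suffices to show that $H$ is
virtually nilpotent.

Make $\G/H$ into a graph by joining $gH$ to $ghsH$ for $h\in H$ and
$s\in S$. This graph is connected, and it is regular of finite degree
because $H$ is commensurated. So $H$ acts on the regular rooted tree
of walks starting at the vertex $H$. The kernel of this action is
$K=\bigcap_{g\in\G}gHg^{-1}$. By Theorems~\ref{theorem:kernel}
and~\ref{theorem:emst}, $H/K$ is virtually nilpotent. By
Lemma~\ref{lemma:rosset}, $K$ is finitely generated. It is normal in
$\G$, so it is virtually nilpotent by Theorem~\ref{theorem:normal}.
Lemma~\ref{lemma:rosset} now shows that $H$ is virtually nilpotent.

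For (a), the Hirsch length of a finitely generated subgroup of $N$
equals its asymptotic dimension \cite{DS}, which is at most
$\asdim X$. An elementary amenable group of finite Hirsch length is
(locally finite)-by-(virtually solvable) \cite{HL}.

For (b), a finitely presented group mapping onto $\Za$ is an HNN
extension with finitely generated base contained in the kernel
\cite{BiS}. The extension is ascending because $\G$ has no nonabelian
free subgroup.
\end{proof}

For the remaining theorems we construct a map from a Euclidean space
to $\G$. By Lemma~\ref{lemma:models}, Theorem~\ref{theorem:main}(a)
applies. We again assume $\G=N\rtimes\Za$, and let $m+1$ be its Hirsch
length. By Theorem~\ref{theorem:kernel}, $N$ contains a finitely
generated torsion-free nilpotent group $A$ of Hirsch length $m$ that
is commensurated in $\G$. Let $A_\Ra$ be its real Malcev completion.
On the finite index subgroup $A_1=A\cap tAt^{-1}$, the map $\alpha$
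agrees with an automorphism $\bar\alpha$ of $A_\Ra$. For $x\in A_\Ra$,
let $[x]$ be a nearest point of $A$ in a left invariant Riemannian
metric. Define
$$\psi:A_\Ra\times\Ra\to\G,\qquad
\psi(x,z)=t^j[\bar\alpha^j(x)],\quad j=\lfloor z\rfloor.$$

Every $y\in A_\Ra$ is within bounded distance of some $a\in A_1$, and
$t\bar\alpha(a)=at$. So $d([y],t[\bar\alpha(y)])$ is bounded.
Together with $\varphi(\psi(x,z))=\lfloor z\rfloor$, this gives a
constant $D$ with the following properties.
\begin{enumerate}
\item[(i)] Every point has a neighborhood whose image under $\psi$ has
diameter at most $D$.
\item[(ii)] We have $d(\psi(x,z),[x])\le D(1+|z|)$.
\item[(iii)] If $d(\psi(x,z),\psi(x',z'))$ stays bounded along a
sequence, then so does $|z-z'|$. If $|z|$ also stays bounded, then
$x^{-1}x'$ stays in a compact set.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{theorem:dl}]
We may assume that $\G$ is infinite, and must show that $m=0$.
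Otherwise, take a nontrivial one-parameter subgroup $x(s)$ of $A_\Ra$,
and consider $\psi(x(s),z)$ for $(s,z)\in[0,R']\times[0,R]$. Choose
first $R$ and then $R'$ large. By (iii), both pairs of opposite sides
then have images as far apart as we wish. By (i), we can apply
Lemma~\ref{lemma:hex} to a fine grid, with $u=h\circ f-h(f(1))$. The
endpoints of the resulting path are a bounded distance apart, since
for $DL(p,q)$ there is no logarithmic term in \eqref{eq:height}. This
is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:lie}]
Put $n=\dim U$. Identify $G$ with $\Ra^{n+1}$ by a diffeomorphism, and
identify $A_\Ra\times\Ra$ with $\Ra^{m+1}$ using exponential
coordinates on $A_\Ra$. The space $G$ is homogeneous and contractible,
hence uniformly contractible. Using (i), we extend over the skeleta of
a fine triangulation and obtain a continuous map
$\Phi:\Ra^{m+1}\to G$ at bounded distance from $f\circ\psi$. By (iii),
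$\Phi$ is proper.

We claim that $\Phi(p)\ne\Phi(-sp)$ for all $s\in[0,1]$, once $p$ is
large enough. Indeed, write $p=(x,z)$ and suppose equality holds. Then
(iii) bounds first $(1+s)z$ and then $(1+s)x$.

So on every large round sphere centered at $0$, the map
$p\mapsto\Phi(p)-\Phi(-p)$ is odd and nowhere zero. The Borsuk--Ulam
theorem gives $m\le n$.

Suppose $m=n$. By Borsuk's theorem the odd map has odd degree. By the
claim, it is homotopic in $\Ra^{n+1}\setminus\{0\}$ to
$p\mapsto\Phi(p)-\Phi(0)$. Thus the proper map $\Phi$ has nonzero
degree, and is onto. Hence $f$ is a quasi-isometry, and $\G$ lies in a
bounded neighborhood of the image of $\psi$. An element of $N$ is then
near a point $\psi(x,z)$ with $|z|$ bounded, so by (ii) it is near
$A$. Therefore $[N:A]$ is finite, and $\G$ is virtually polycyclic.

Conversely, suppose $f$ is a quasi-isometry. Then
$\asdim\G=\asdim G=n+1$. Asymptotic dimension is subadditive in
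extensions, and for a countable group it is the supremum over finitely
generated subgroups \cite{DS}. So $\asdim\G\le m+1$, and $m=n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:sol}]
We may assume that $\G$ is infinite. Apply Theorem~\ref{theorem:lie}.
If $m=2$, then $\G$ is quasi-isometric to $\Sol$ and has a finite
index subgroup $\Za^2\rtimes\Za$. This group has exponential growth,
so its monodromy is hyperbolic, and it is virtually a lattice in
$\Sol$. If $m\le1$, then (b) holds by Theorem~\ref{theorem:main}(a).

Suppose that $m\le1$ and that $\G$ is finitely presented. Then $\G_0$
is the ascending HNN extension given by an injective endomorphism of a
group $H$ which is virtually $\Za^m$. If $m=0$, then $\G$ is virtually
cyclic. Let $m=1$, and let $F$ be the largest finite normal subgroup
of $H$. The group $H/F$ is infinite cyclic or infinite dihedral, so
its infinite subgroups have no nontrivial finite normal subgroups.
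Hence the endomorphism maps $F$ into, and so onto, itself. It also
preserves the translation subgroup of $H/F$ and the complement of that
subgroup. Thus $\G_0/F$ has a finite index subgroup $BS(1,q)$ with
$q\ge1$. The case $q=1$ would give a quasi-isometric embedding of
$\Za^2$ in $\Sol$. This contradicts Theorem~\ref{theorem:average},
applied to the two coordinate homomorphisms of $\Za^2$.
\end{proof}

\subsection{Remarks on higher rank}\label{subsection:higher}

The main obstacle to answering Question~\ref{question} in general is
Step~\ref{step:growth}. When the height takes values in $\Ra^k$, the
analogue of Lemma~\ref{lemma:hex} concerns cubes of dimension $k+1$.
Our rectangles are obtained by pushing a path in $K$ along $t$, which
needs only finite generation of $K$. For cubes we would need $k$
independent directions in which to push, together with controlled
fillings of loops and higher dimensional cycles in $K$. The hypotheses
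of Question~\ref{question} do not appear to provide either.

\end{document}
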